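\documentclass[10pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\Alg}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sO}{\mathsf{O}}
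\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\jet}{\mathrm{j}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\slo}{\mathrm{slo}}
\newcommand{\vx}[1]{\langle #1\rangle}

\begin{document}

\title{Infinitely many attractors \\ for elliptic diffusions with invariant faces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider diffusions on a cube or a simplex that preserve every face and are elliptic within each face. Such a diffusion has finitely many ergodic measures, and in dimensions $1$ and $2$ its long-term statistics generically take one of finitely many forms. We show that this finiteness fails in high dimension. For every $d\ge31$ there is an open set of drifts in which a generic drift has infinitely many statistical attractors, whatever the noise: infinitely many distinct sets occur with positive probability as the set of limit points of the empirical measures. Finiteness is not typical in the sense of Kolmogorov either. For all $k$ and $r$, in large enough dimension, there is an open set of $C^r$ families with $k$ parameters in which a generic family has infinitely many attractors at every parameter value. The examples include stochastic replicator equations with linear payoffs. Ergodic attractors, by contrast, stay simple in all dimensions: under relative ellipticity we prove the conjecture of Bakhtin, Raqu\'epas and Young on attracting faces.

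\medskip
\noindent\textit{MSC 2020}\quad 37A25, 37C29, 37H30, 60J60

\noindent\textit{Keywords}\quad diffusion, invariant face, nonergodic attractor, heteroclinic network, Newhouse phenomenon, blender
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the number of different futures available to a diffusion whose noise degenerates on the boundary. The phase space is a polytope, every face is invariant, and the noise is elliptic along each face. The frequencies of competing species or strategies evolve in this way, and so does the composition of a scalable reaction network \cite{FH,LKYJ}.

Noise is expected to simplify dynamics. A deterministic system can have infinitely many sinks, and this is generic in some open sets of systems \cite{New}. After a nondegenerate random perturbation, only finitely many statistical behaviors remain \cite{Ara}. Invariant faces appear to do little harm to this principle, because each face carries at most one invariant probability measure.

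The empirical measures of a trajectory attracted to the boundary need not converge, however. Its statistics are then described by the set of their limit points, and one asks which sets can occur. Bakhtin, Raqu\'epas and Young \cite{BRY} answered this in dimensions $1$ and $2$. Under generic hyperbolicity assumptions the list is finite, and each entry is an ergodic measure or a closed polygon of nonergodic measures. Hening, Nguyen and Schreiber \cite{HNS} obtained a similar classification for three interacting species. They present it as a stochastic form of Palis' finiteness conjecture \cite{Pal}, and conjecture that it extends to more species. Describing the long-term statistics of generic diffusions in all dimensions is also the program proposed in \cite[Sections~2.3 and~8.1]{BRY}.

We show that no genericity assumption can make the list finite in high dimension. On a cube or simplex of dimension at least $31$, there is an open set of diffusions in which a generic diffusion has infinitely many nonergodic attractors. Each is selected with positive probability from every interior starting point. The conditions involve only the eigenvalues of the drift at the vertices, so the noise may be as strong as one likes. In higher dimensions still, the same behavior occurs at every parameter value of locally generic families.

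The reason is that noise of fixed strength becomes weak near the boundary. In logarithmic coordinates, a trajectory at distance $N$ from the origin follows a piecewise linear flow with errors of order $\sqrt N$. If $N$ grows geometrically, the relative errors are summable. Every sink of the projectivized flow with this growth therefore traps the diffusion with positive probability, however small its basin. We build a network of edges whose flow implements prescribed linear maps, and we choose these maps so that arbitrarily small changes of the eigenvalues create new sinks. The last step adapts the ideas of Newhouse and the parablenders of Berger \cite{Ber} to a setting with finitely many parameters and no curvature.

All of this complexity is nonergodic. We also prove that a face of the cube attracts with positive probability as soon as its invariant measure has negative transversal Lyapunov exponents, as conjectured in \cite{BRY}. Related work is discussed in Section~\ref{sec:discussion}.

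\section{Main results}

\subsection{Setting}

Let $\X\subset\R^d$, $d\ge2$, be a convex polytope in which every vertex lies on exactly $d$ facets, such as a cube or a simplex. Facets are closed. Faces are relatively open, and the interior $\X^\circ$ counts as a face. We consider the Stratonovich equation
\begin{equation}\label{eq:sde}
\mathrm dX(t)=b(X(t))\dd t+\sum_i\sigma_i(X(t))\circ\mathrm dW_i(t),
\end{equation}
where the $W_i$ are finitely many independent Brownian motions. The following assumptions, taken from \cite[Section~8.1]{BRY}, are in force throughout.

\begin{assumption}[\textbf{Smoothness}]
The vector fields $b$ and $\sigma_i$ are $C^\infty$ in a neighborhood of $\X$.
\end{assumption}

\begin{assumption}[\textbf{Invariance of faces}]
They are tangent to every face.
\end{assumption}

\begin{assumption}[\textbf{Relative ellipticity}]\label{as:ell}
For every face $F$ and every $x\in F$, the vectors $\sigma_i(x)$ span $T_xF$.
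\end{assumption}

Each face is then invariant, and the diffusion restricted to it reaches every nonempty open subset with positive probability. A face $F$ carries at most one invariant probability measure $\pi_F$, which is ergodic and has support $\overline F$.

Let $X^x$ be the solution started at $x$. We write $\mu^x_t=\frac1t\int_0^t\delta_{X^x(s)}\dd s$, and we let $\Gamma^x$ be the random set of weak limit points of $\mu_t^x$ as $t\to\infty$.

\begin{definition}
A set $\Gamma$ of probability measures is a \emph{statistical attractor} if $\mathbf P\{\Gamma^x=\Gamma\}>0$ for every $x\in\X^\circ$.
\end{definition}

Let $\FF$ be the set of facets. For $f\in\FF$, fix an affine function $w_f$ that vanishes on $f$ and satisfies $0<w_f\le1$ on $\X^\circ$. At a vertex $v$, the functions $w_f$ with $f\ni v$ are coordinates in which $Db(v)$ is diagonal. We denote its eigenvalues by $\lambda_f(v)$. The collection $\lambda(b)=(\lambda_f(v))_{v\in f}$ is the \emph{eigenvalue data} of $b$, and $\DD$ is the finite-dimensional space of all such collections.

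The derivative of $w_f$ along each vector field in \eqref{eq:sde} is $w_f$ times a smooth function on $\X$. Hence $Y_f=-\ln w_f\ge0$ satisfies an It\^o equation
\begin{equation}\label{eq:Y}
\mathrm dY_f(X)=\alpha_f(X)\dd t+\sum_i s_{fi}(X)\dd W_i
\end{equation}
with coefficients that are smooth on the closed polytope. The It\^o correction vanishes at the vertices because the $\sigma_i$ do. Thus $\alpha(v)$ equals the \emph{velocity} $V(v)\in\R^\FF$ defined by
\[
V_f(v)=-\lambda_f(v)\quad\text{if }v\in f,\qquad V_f(v)=0\quad\text{otherwise}.
\]

\subsection{Attracting faces}

If a boundary face $F$ carries an invariant probability measure, its \emph{transversal Lyapunov exponents} are the numbers $\Lambda_f(F)=-\int\alpha_f\dd\pi_F$ for the facets $f\supset F$. The face is \emph{attracting} if they are all negative. The following is \cite[Conjecture~8.1]{BRY} for relatively elliptic diffusions. Nothing is assumed about the dynamics near the boundary of $F$.

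\begin{theorem}[Attracting faces]\label{thm:face}
Let $F$ be an attracting face of $\X=[0,1]^d$. For every $x\in\X^\circ$, with positive probability, $\mu_t^x\to\pi_F$ and the set of limit points of $X^x(t)$ is $\overline F$.
\end{theorem}

Conversely, if $\mu^x_t\to\pi_F$ with positive probability, then \eqref{eq:Y} and $Y_f\ge0$ give $\Lambda_f(F)\le0$. So when the exponents are nonzero, the ergodic attractors on the boundary are exactly the measures of the attracting faces.

\subsection{Stable cycles}

An oriented edge $e$ from $v$ to $v'$ \emph{leaves} one facet $f\ni v$ and \emph{joins} one facet $f'\ni v'$. The other $d-1$ facets through $v$ contain $e$. Let $H_e\subset\R^\FF$ be the space of vectors supported on these $d-1$ facets, and let $H_e^+$ be its open positive cone. If $\lambda_f(v)>0$ and $y$ is supported on the facets through $v$, set
\[
\tau_e(y)=y_f/\lambda_f(v),\qquad P_ey=y+\tau_e(y)V(v)\in H_e .
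\]
In words, $y$ moves with velocity $V(v)$ until its coordinate $y_f$ vanishes.

Consider a closed path $\cC=(e_1,\dots,e_n)$, where $e_i$ goes from $v_{i-1}$ to $v_i$, and put $e_0=e_n$. Suppose each $e_i$ leaves a facet whose eigenvalue at $v_{i-1}$ is positive. A vector $y^0\in H^+_{e_0}$ \emph{follows} $\cC$ if
\[
\tau_i:=\tau_{e_i}(y^{i-1})>0\quad\text{and}\quad y^i:=P_{e_i}y^{i-1}\in H^+_{e_i},\qquad i=1,\dots,n.
\]

\begin{definition}
The path $\cC$ is a \emph{stable cycle} if the map $P_{e_n}\cdots P_{e_1}$ of $H_{e_0}$ has an algebraically simple eigenvalue $\rho>1$, strictly larger than the moduli of the other eigenvalues, with an eigenvector $y^0$ that follows $\cC$.
\end{definition}

A cycle may pass many times through the same vertex. On the square, $\rho$ is the stability index of \cite{BRY}.

Extend the data of a stable cycle to all $i\in\mathbb Z$ by $v_{i+n}=v_i$ and $\tau_{i+n}=\rho\tau_i$. Let $t_i=\sum_{l\le i}\tau_l$, let $v(t)=v_{i-1}$ for $t\in[t_{i-1},t_i)$, and define
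\[
\nu_t=\frac1t\int_0^t\delta_{v(s)}\dd s,\qquad \Gamma(\cC)=\{\nu_t:t>0\}.
\]
Since $\nu_{\rho t}=\nu_t$, the set $\Gamma(\cC)$ is a closed polygon. It is not a single point, and each of its elements gives positive mass to every vertex of $\cC$.

\begin{theorem}[Stable cycles]\label{thm:cycle}
If $\cC$ is a stable cycle, then $\Gamma(\cC)$ is a statistical attractor.
\end{theorem}

\subsection{Infinitely many attractors}

Our main results are the next two theorems.

\begin{theorem}[Generic diffusions]\label{thm:main}
Let $\X$ be the cube or the simplex of dimension $d\ge31$. There are a nonempty open set $\mathcal U\subset\DD$, a dense $G_\delta$ subset $\mathcal R$ of $\mathcal U$, and a set $\cV$ of vertices with the following property. Every diffusion \eqref{eq:sde} with $\lambda(b)\in\mathcal R$ has infinitely many statistical attractors. More precisely, it has stable cycles $\cC_1,\cC_2,\dots$ for which the numbers
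\[
\min\{\nu(\cV):\nu\in\Gamma(\cC_n)\}
\]
are positive and tend to $0$.
\end{theorem}

\begin{theorem}[Generic families]\label{thm:family}
For all integers $k\ge1$ and $r\ge0$ there is $d_0$ such that the following holds on the cube and on the simplex of any dimension $d\ge d_0$. There are a nonempty open set $\cW\subset C^r([0,1]^k,\DD)$ and a dense $G_\delta$ subset of $\cW$ such that, for every family $(\lambda^a)$ in this subset and \emph{every} $a\in[0,1]^k$, each diffusion with eigenvalue data $\lambda^a$ has infinitely many statistical attractors.
\end{theorem}

\begin{remark}\label{rem:open}
The map $b\mapsto\lambda(b)$ is linear and continuous. It has a linear right inverse, obtained by cutting off the fields $w_f\partial_{w_f}$ near each vertex, so it is open. Both theorems therefore hold with $\DD$ replaced by the space of admissible drifts, or of all admissible coefficients, in the $C^\infty$ topology. A generic hypothesis on the coefficients, whatever its form, is compatible with infinitely many attractors.
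\end{remark}

The phenomenon already occurs in a classical model. Consider the scalable system
\begin{equation}\label{eq:repl}
\mathrm dN_i=N_i\,(\mathsf AX)_i\dd t+\varsigma_iN_i\circ\mathrm dW_i,\qquad X=N/(N_1+\dots+N_n),
\end{equation}
with an $n\times n$ payoff matrix $\mathsf A$ and nonzero constants $\varsigma_i$. The frequency vector $X$ solves the stochastic replicator equation of \cite{FH}.

\begin{corollary}\label{cor:repl}
For $n\ge32$ there is a nonempty open set of payoff matrices in which a generic matrix has infinitely many statistical attractors, for all noise intensities $\varsigma_i\neq0$. For some of these matrices, the growth rate $\liminf_{t\to\infty}t^{-1}\ln\sum_iN_i(t)$ takes infinitely many values with positive probability.
\end{corollary}

\section{Local behavior near an attracting face}

In this section we prove Theorem~\ref{thm:face}. We steer the diffusion toward a trajectory that lies in $F$, using a control of finite energy.

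By symmetry, $F=(0,1)^n\times\{0\}^{d-n}$. Write $x=(x',x'')$ accordingly, and let $Z_i=\ln(X_i/(1-X_i))$ for $i\le n$. Then $\mathrm dZ=a(X)\dd t+s(X)\dd W$ with $a$ and $s$ smooth on $\X$. On $F$ the matrix $s$ has rank $n$, so it has a continuous right inverse $s^+$. (If $n=0$, take $D=0$ and $u=0$ below.) Throughout, $f$ ranges over the facets containing $F$, and $4\eps=\min_f|\Lambda_f(F)|$.

By the ergodic theorem, we can start a solution $\tilde X$ at a point of $F$ from which the empirical measures converge almost surely to $\pi_F$. Fix a continuous $\chi:F\to[0,1]$ with compact support and $p=\int\chi\dd\pi_F>0$. We will choose constants $K$, $H$ and $\eta\in(0,1)$, in this order. Put $\kappa(t)=\eta^2\ee^{-2\eps t}$.

Let $\hat X$ start at $x\in\X^\circ$ and solve the equation with $\mathrm dW$ replaced by $\mathrm dW+u\dd t$, where
\begin{gather*}
u=-K\chi(\tilde X)s^+(\tilde X)D\,\mathbf 1_{\{t<\zeta\}},\qquad D=\hat Z-\tilde Z,\\
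\zeta=\inf\{t:|\hat X''(t)|\ge\kappa(t)\text{ or }|D(t)|\ge\eta\ee^{-\eps t}\}.
\end{gather*}
For $t<\zeta$ we have $|\hat X-\tilde X|\le|D|+\kappa\le2\eta\ee^{-\eps t}$ and $|u|\le CK\eta\ee^{-\eps t}$. Thus $\int_0^\infty|u|^2\dd t$ is bounded. By Girsanov's theorem, the laws of $\hat X$ and $X^x$ on $C([0,\infty),\X)$ are equivalent.

For small $\eta$, the matrix $s(\hat X)s^+(\tilde X)$ is within $1/2$ of the identity whenever $t<\zeta$ and $\chi(\tilde X)>0$. Applying It\^o's formula to $Q=|D|^2+\kappa^2$ gives, for $t<\zeta$,
\begin{equation}\label{eq:Q}
\mathrm d\ln Q\le\big(C_0-K\chi(\tilde X)|D|^2/Q\big)\dd t+\mathrm dM,\qquad \mathrm d\langle M\rangle\le C_0\dd t.
\end{equation}
Here $M$ is a martingale stopped at $\zeta$, and $C_0$ does not depend on $K$, $\eta$ or $x$. Choose $K$ so that $Kp/2-C_0\ge4\eps$.

Let $M_f$ be the martingale part of $Y_f(\hat X)$. By the ergodic theorem and the exponential martingale inequality, there is $H$, independent of $\eta$ and $x$, such that with probability at least $1/2$, for all $t\ge0$,
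\[
\frac K2\Big|\int_0^t(\chi(\tilde X)-p)\Big|+|M(t)|+\sum_f\Big(\Big|\int_0^t(\alpha_f(\tilde X)+\Lambda_f(F))\Big|+|M_f(t)|\Big)\le H+\frac{\eps t}2 .
\]
We claim that $\zeta=\infty$ on this event, provided that $\eta$ is small, $|D(0)|<\eta^2$, and $|x''|$ is small in terms of $\eta$ and $H$.

First, for small $\eta$ the control and the difference $\alpha_f(\hat X)-\alpha_f(\tilde X)$ contribute at most $1$ to $Y_f(\hat X)$ up to time $\zeta$. Hence $Y_f(\hat X(t))\ge Y_f(x)+3\eps t-H-1$ for $t\le\zeta$. If $|x''|$ is small, this gives $|\hat X''(t)|<\kappa(t)$.

Second, for finite $t\le\zeta$ let $t'$ be the last time in $[0,t]$ at which $|D|\le\kappa$. On $(t',t)$ we have $|D|^2/Q\ge1/2$, so \eqref{eq:Q} gives
\[
|D(t)|^2\le2\kappa(t')^2\exp\big(-4\eps(t-t')+2H+\eps t\big)=2\eta^4\ee^{2H}\ee^{-3\eps t}.
\]
This is smaller than $\eta^2\ee^{-2\eps t}$ when $2\eta^2\ee^{2H}<1$. The claim follows.

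On $\{\zeta=\infty\}$ we have $|\hat X-\tilde X|\to0$. So the empirical measures of $\hat X$ converge to $\pi_F$, and its set of limit points is $\overline F$. By equivalence of laws, the theorem holds for all $x$ in a nonempty open set. That set is reached with positive probability from every point of $\X^\circ$, and the Markov property completes the proof. \qed

\section{Heteroclinic behavior along a stable cycle}

Here we prove Theorem~\ref{thm:cycle}. We first control the crossing of an edge, then the passage near a vertex, and finally iterate. The positive constants $c$ and $C$ depend on the coefficients and on the cycle.

\subsection{Evolution along a single edge}

The facet joined by $e_i$ has coordinate $0$ in $y^i$. Since $\tau_{i+1}>0$, it is not the facet left by $e_{i+1}$, so its coordinate in $y^{i+1}$ is positive. Its eigenvalue at $v_i$ is therefore negative.

For an edge $e$ of $\cC$ that leaves $f$ and joins $f'$, let $Z_e=Y_{f'}-Y_f$. This function increases from $-\infty$ to $+\infty$ along $e$.

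\begin{lemma}\label{lem:edge}
There is a $C^2$ function $G:\R\to\R$, with $G'$ between two positive constants, such that for each edge $e$ of $\cC$ the It\^o drift of $G(Z_e(X))$ is at least $c$ in a neighborhood of $\overline e$.
\end{lemma}

\begin{proof}
The drift $\alpha_{f'}-\alpha_f$ of $Z_e$ is continuous on $\X$ and positive at both endpoints of $e$. The diffusion coefficient of $Z_e$ is continuous on $\X$, and positive on the open edge by Assumption~\ref{as:ell}. So there are $R_0,c_0>0$ such that, near $\overline e$, the drift is at least $c_0$ where $|Z_e|\ge R_0$ and the diffusion coefficient is at least $c_0$ where $|Z_e|\le R_0$. Take $G$ convex, with $G'$ between two positive constants and $G''=K_0G'$ on $[-R_0,R_0]$ for a large $K_0$.
\end{proof}

\subsection{Evolution near a single vertex}

Fix $i$, and write $e=e_{i-1}$, $e'=e_i$ and $v=v_{i-1}$. We abbreviate $Y(X(t))$ to $Y(t)$, and similarly for $Z_e$.

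\begin{lemma}\label{lem:vertex}
There is $\delta_0>0$ with the following property. Suppose $|Z_e(x)|\le1$, and suppose the projection $y$ of $Y(x)$ onto $H_e$ satisfies $|y/N-y^{i-1}|\le\delta_0$ for some $N\ge C$. Let $T=\inf\{t:Z_{e'}(t)=0\}$. Then, with probability at least $1-C\exp(-cN^{1/3})$,
\[
|T-\tau_{e'}(y)|+|Y(T)-P_{e'}y|+\mathrm{Leb}\{t\le T:|X(t)-v|>1/N\}\le CN^{2/3}.
\]
\end{lemma}

\begin{proof}
We use the elementary fact that if $w_f(x)\le s$ for all facets $f$ containing a face, then $x$ is within $Cs$ of that face. In particular, $x$ is close to $\overline e$. Since $|Z_e(x)|\le1$, it stays away from the endpoints, so $|Y(x)-y|\le C$.

Let $\tau=\tau_{e'}(y)$ and $\ell(t)=y+tV(v)$. For small $\delta_0$ there is $c_1>0$ such that
\begin{itemize}
\item for $t\in[0,\tau/2]$, we have $\ell_f(t)\ge2c_1N$ for all facets $f\supset e$;
\item for $t\in[\tau/2,\tau+c_1N]$, we have $\ell_f(t)\ge2c_1N$ for all facets $f\supset e'$.
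\end{itemize}
Let $S$ be the minimum of $T$, of $\tau+c_1N$, and of the first time at which $|Y(t)-\ell(t)|\ge c_1N$. We work on the event that the martingale parts of all the $Y_f$, of $G(Z_e)$ and of $G(Z_{e'})$ are bounded by $N^{2/3}$ on $[0,\tau+c_1N]$. Their quadratic variations grow at bounded rates, so this event has the stated probability.

On $[0,S\wedge\tau/2]$, the process is within $C\ee^{-c_1N}$ of $\overline e$. Lemma~\ref{lem:edge} gives $G(Z_e(t))\ge G(-1)+ct-N^{2/3}$. Hence $Z_e(t)\ge N^{2/3}$ for $t\ge CN^{2/3}$ in this interval. The coordinate of the facet joined by $e$ is at least $Z_e$, so $X(t)$ is then within $C\exp(-N^{2/3})$ of $v$.

On $[\tau/2,S]$, the process is within $C\ee^{-c_1N}$ of $\overline{e'}$. As long as $Z_{e'}\le-N^{2/3}$, it is within $C\exp(-N^{2/3})$ of $v$. Let $t'$ be the first time in this interval with $Z_{e'}\ge-N^{2/3}$, if there is one. Since $Z_{e'}\le0$ up to time $S$, Lemma~\ref{lem:edge} gives
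\[
c(S-t')\le G(0)-G(-N^{2/3})+2N^{2/3}\le CN^{2/3}.
\]

Thus, outside a subset of $[0,S]$ of measure $CN^{2/3}$, the process is within $C\exp(-N^{2/3})$ of $v$. By \eqref{eq:Y}, we obtain $|Y(t)-\ell(t)|\le CN^{2/3}$ on $[0,S]$. If $e'$ leaves the facet $f$, it follows that
\[
Z_{e'}(t)=\lambda_f(v)(t-\tau)+O(N^{2/3})\qquad\text{on }[0,S].
\]
As $Z_{e'}\le0$ there, $S\le\tau+CN^{2/3}$. For large $N$ this forces $S=T$, and $Z_{e'}(T)=0$ gives $|T-\tau|\le CN^{2/3}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cycle}}

Let $P=P_{e_n}\cdots P_{e_1}$. Write vectors of $H_{e_0}$ as $Ny^0+w$, with $w$ in the $P$-invariant complement of $y^0$. Choose $\rho'\in(1,\rho)$ and a norm such that $|Pw|\le\rho'|w|$ on this complement.

Suppose $|Z_{e_0}(x)|\le1$ and the projection of $Y(x)$ satisfies $|w|\le\delta_1N$, with $\delta_1$ small and $N$ large. We can then apply Lemma~\ref{lem:vertex} $n$ times in succession, using the strong Markov property. With probability at least $1-C\exp(-cN^{1/3})$, the process makes one turn and returns to $\{Z_{e_0}=0\}$ with coordinates
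\[
N'=\rho N+O(N^{2/3}),\qquad w'=Pw+O(N^{2/3}).
\]
For large $N$ these satisfy $N'\ge\rho'N$ and $|w'|\le\delta_1N'$, so the argument can be repeated. The failure probabilities are summable. If the initial $N$ is large, all turns succeed with probability at least $1/2$.

On this event, the coordinates after $m$ turns satisfy $N_m/\rho^m\to N_\infty\in(0,\infty)$ and $w_m/N_m\to0$. Hence passage number $l$ lasts $N_\infty\tau_l(1+o(1))$, and all but a vanishing fraction of it is spent within $o(1)$ of $v_{l-1}$. Since the $t_l$ grow geometrically, $\mu^x_t-\nu_{t/N_\infty}\to0$ weakly. Therefore $\Gamma^x=\Gamma(\cC)$.

The admissible starting points contain a nonempty open set, which is reached with positive probability from every point of $\X^\circ$. The Markov property completes the proof. \qed

\section{A network that implements prescribed linear maps}

The rest of the argument is deterministic. We treat Theorems~\ref{thm:main} and~\ref{thm:family} together, the first being the case $k=0$. In that case the parameter set $\II=[0,1]^k$ is a point, and all the function spaces below are $\R$.

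\subsection{The model maps}

Let $\JJ$ be the algebra of polynomials in $k$ variables modulo terms of degree above $r$. The sum of the absolute values of the coefficients is a submultiplicative norm on $\JJ$. For $a\in\II$, the Taylor polynomial at $a$ defines a homomorphism $\jet_a:C^r(\II)\to\JJ$. Put $\|\varphi\|_r=\sup_a\|\jet_a\varphi\|$. Vectors and matrices carry the maximum of the norms of their entries.

The polynomials of degree at most $r$ whose jet at some point of $\II$ has norm at most $1$ form a compact set. A finite $\frac12$-net of this set for $\|\cdot\|_r$ gives a finite set $\cP$ of polynomials of degree at most $r$ such that
\begin{equation}\label{eq:net}
\text{for all }a\in\II\text{ and }p\in\JJ\text{ with }\|p\|\le1,\text{ some }q\in\cP\text{ has }\|p-\jet_aq\|\le\tfrac12 .
\end{equation}
For $k=0$ we take $\cP=\{-\frac12,\frac12\}$.

The alphabet $\cJ$ consists of the symbol $0$, two symbols $\inn(\kappa)$ and $\out(\kappa)$ for each \emph{color} $\kappa\in\{0,1\}^k$, and two \emph{steering} symbols $\pos(q)$ and $\slo(q)$ for each $q\in\cP$. Let $K=|\cJ|$, so that $K=7$ when $k=0$. Set
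\[
\Delta=\frac1{12K},\qquad L=100K,\qquad R=4\big(1+\max_{q\in\cP}\|q\|_r\big).
\]
Choose distinct multiples $c_j\in[0,\frac1{12})$ of $\Delta$, for $j\in\cJ$, with $c_0=0$.

Fix $d\ge4K+3$. On $\R^{d-1}$ we use coordinates $(h,u,z,g)$, with $g\in\R^{d-4}$. The \emph{model map} $M_j^0$ is given by $h'=h$, $g'=0$ and
\[
\begin{array}{lll}
j=0\text{ or }j=\inn(\kappa):&u'=L(u-c_jh),&z'=0,\\[2pt]
j\text{ steering}:&u'=L(u-c_jh),&z'=\beta_j(z-q_jh)+q'_ju',\\[2pt]
j=\out(\kappa):&u'=z,&z'=0.
\end{array}
\]
Here $(\beta_j,q_j,q_j')=(\frac32,q,0)$ for $j=\pos(q)$, and $(\beta_j,q_j,q_j')=(\frac23L,0,q)$ for $j=\slo(q)$. These matrices depend on $a\in\II$ through $q$. The map $M_j^0$ is to be applied on the cone
\[
D_j=\{h>0,\ |u-c_jh|\le\Delta h/4,\ |z|\le3Rh,\ |g|\le h\}.
\]

In the chart $h=1$, the map $M^0_0$ has a saddle with unstable line $\{z=0,\ g=0\}$ and stable hyperplane $\{u=0\}$. The map $\inn$ followed by the map $\out$ sends this line into this hyperplane, which is a homoclinic tangency. A perturbation spoils both the position and the slope of the line. The steering maps will be used to correct the two errors.

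\subsection{The realization}

\begin{proposition}\label{prop:real}
Let $\X$ be the cube or the simplex of dimension $d$, and let $\delta>0$. There are an edge $e_*$, closed paths ending with $e_*$ (the \emph{routes}) indexed by $\cJ$, linear coordinates $(h,u,z,g)$ on $H=H_{e_*}$, a number $\eps\in(0,\frac12)$ and a nonempty open set $\cW\subset C^r(\II,\DD)$ with the following properties. For a family in $\cW$, let $\eps^{-2}M_j$ be the product of the maps $P_e$ along route $j$.
\begin{enumerate}[\rm(a)]
\item $\|M_j-M_j^0\|_r<\delta$.
\item For every $a$, we have $M_j(a)D_j\subset H^+$. Every vector in $D_j\cap H^+$ follows route $j$, with total duration between $h/C$ and $Ch$. The constant $C$ is uniform over $\cW$.
\item There are matrices $\sO_j$ and $\sI_j$, within $\delta$ in $\|\cdot\|_r$ of the inclusion of and the projection onto the coordinates $(h,u,z)$, such that for every $3\times3$ matrix function $\Theta$ one can replace $M_j$ by $M_j+\sO_j\Theta\sI_j$. This is done by adding a fixed linear function of $\Theta$ to the eigenvalues at vertices that lie on no other route.
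\item Route $j$ has a vertex $v^j$ that lies on no other route.
\end{enumerate}
The matrices $M_j$, $\sO_j$ and $\sI_j$ are smooth functions of the eigenvalues along route $j$.
\end{proposition}

\begin{proof}
\emph{The routes.} Use the standard coordinates $x_i$ on the cube, or barycentric coordinates on the simplex. Call the facet $\{x_i=0\}$ \emph{register} $i$, and let $\vx i$ be the vertex given by the $i$-th unit vector. The \emph{content} of a facet is the corresponding coordinate of $y$.

There are at least $4K+3$ registers. Name them $B_1,B_2,B_3$ and $S_j,A_{j1},A_{j2},A_{j3}$ for $j\in\cJ$. The $S_j$ are \emph{selectors}. Any remaining register is a spare selector $S_i$, to which we assign $c_i=1$. Route $j$ is
\[
\vx{B_3}\to\vx{S_j}\to\vx{A_{j1}}\to\vx{A_{j2}}\to\vx{A_{j3}}\to\vx{B_1}\to\vx{B_2}\to\vx{B_3}.
\]
In the simplex, the move $\vx i\to\vx{i'}$ is a single edge, which leaves register $i'$. In the cube it consists of two edges through $\vx i+\vx{i'}$. The first leaves register $i'$. The second, which we call \emph{idle}, leaves the facet $\{x_i=1\}$. In both cases we say that register $i'$ is \emph{read} at $\vx i$. All routes end with the same edge $e_*$, and (d) holds with $v^j=\vx{S_j}$.

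\emph{The velocities.} Define
\[
T_A(h,u,z)=(h,\ u+C_Ah,\ z+C_Ah),\qquad T_B(h,u,z)=(u+C_Bh,\ z+C_Bh,\ h).
\]
Here $C_A$ exceeds $1+\max(|u|,|z|)/h$ on all the sets $D_j$ and $M_j^0(a)D_j$. Let $Q_j=T_B\bar M_j^0T_A^{-1}$, where $\bar M^0_j$ is the $(h,u,z)$ block of $M_j^0$. In the first two rows of $Q_j$, the constant $C_B$ appears only as an added term in the first column. So we can choose $C_B>C_A+1$ so large that, for $A=T_A(h,u,z)$ coming from $D_j$, all the partial sums $\sum_{l'\le l}(Q_j)_{il'}A_{l'}$ are positive.

Consider also the following linear forms in $B=(B_1,B_2,B_3)$:
\begin{equation}\label{eq:forms}
\begin{gathered}
A_{i1}=B_3,\qquad A_{i2}=B_1-(C_B-C_A)B_3,\qquad A_{i3}=B_2-(C_B-C_A)B_3,\\
S_i=(1-c_i)B_1+(C_Bc_i+c_i^2/2)B_3 .
\end{gathered}
\end{equation}
At $B=T_B(h,u,z)$ they take the values $(A_{i1},A_{i2},A_{i3})=T_A(h,u,z)$ and
\begin{equation}\label{eq:sel}
S_i(h,u)=u+C_Bh-\frac{u^2}{2h}+\frac{(u-c_ih)^2}{2h}.
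\end{equation}

We define a base family by setting $V_f(v)=\eps$ for all $v$ and all $f\ni v$, with these exceptions.
\begin{itemize}
\item At each vertex of a route, the facet about to be left has velocity $-1$. At $\vx{B_3}$, all selectors have velocity $-1$.
\item \emph{First transfer.} At the vertex where $A_{jl}$ is read, add $\eps^{-1}$ times column $l$ of $Q_j$ to the velocities of $(B_1,B_2,B_3)$.
\item \emph{Second transfer.} At each vertex where $B_l$ is read, add to the velocity of every $A_{il'}$ and $S_i$ the coefficient of $B_l$ in \eqref{eq:forms}, multiplied by $\eps^{-1}$.
\end{itemize}
The register $A_{j3}$ does not contain the vertex $\vx{A_{j3}}$, where $B_1$ is read. This causes no conflict, since its coefficient of $B_1$ is zero.

\emph{The coordinates.} A vector in $H$ lists the contents of all registers except $B_2$ and $B_3$, and in the cube also the content of $\{x_{B_3}=1\}$. Set $(h,u,z)=T_A^{-1}(A_{01},A_{02},A_{03})$. Let $\sqrt\eps\,g$ be the list of the differences $A_{il}-A_{0l}$ for $i\ne0$, the differences $S_i-S_i(h,u)$, the content of $B_1$ and, in the cube, the content of $\{x_{B_3}=1\}$.

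\emph{Proof of} (a) \emph{for the base family.} Apply the maps $P_e$ of route $j$ to a vector with bounded coordinates $(h,u,z,g)$. The first step has duration $O(1)$ and changes the contents of the non-selectors by $O(\eps)$.

An idle step lasts $\eps$ times the time elapsed since its facet was joined, plus $O(\sqrt\eps)$ in the case of the first one. So every idle step has duration $O(1)$ and changes the contents of the registers by $O(\eps)$.

The three steps of the first transfer have durations $T_A(h,u,z)+O(\sqrt\eps)$. They leave in the $B$-registers the vector
\[
\eps^{-1}\big(T_B\bar M_j^0(h,u,z)+O(\sqrt\eps)\big).
\]
Up to $O(1)$, its entries are the durations of the three steps of the second transfer. At the end of the route, the contents of all the $A_{il}$ and $S_i$ equal $\eps^{-1}$ times the forms \eqref{eq:forms} of these three durations, up to $O(1)$. The remaining contents are $O(1)$.

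After multiplication by $\eps^2$, the new $(h,u,z)$ is $\bar M^0_j(h,u,z)+O(\sqrt\eps)$ and the new $g$ is $O(\eps^{3/2})$. The computation uses only sums and products, so it is valid in the norm $\|\cdot\|_r$. Hence $M_j=M_j^0+O(\sqrt\eps)$.

\emph{Proof of} (b) \emph{for the base family.} Take $y\in D_j$ with $h=1$, and let $\eps$ be small. The durations of the two transfers are positive to leading order. So are the final contents of the $A_{il}$ and $S_i$. The other facets containing $e_*$ are joined near the end of the route, and then fill at rate $\eps$ during steps of positive duration. Thus $M_jy\in H^+$.

Suppose in addition that all contents of $y$ are nonnegative. During each step, every available facet other than the one being left gains content, with three possible exceptions.
\begin{itemize}
\item The selectors decrease at $\vx{B_3}$. By \eqref{eq:sel}, $S_i(1,u)-S_j(1,u)\ge\Delta^2/4$ for $i\ne j$. So the other selectors are still positive when $S_j$ is emptied.
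\item The $B$-registers may decrease in the first transfer. They stay positive by the choice of $C_B$.
\item The registers $A_{i2}$ and $A_{i3}$ decrease while $B_3$ is read. They end positive by the choice of $C_A$.
\end{itemize}
Hence all durations are positive, and all intermediate vectors lie in the open positive cones.

\emph{Proof of} (c). Add $\eps^{-1}T_B\Theta T_A^{-1}$ to the matrix of $B$-velocities in the first transfer of route $j$. No $B$-register is read before this transfer ends, so its three durations do not change. Let $T_A\sI_jy$ be the vector of these durations. The $B$-contents at the end of the transfer change by exactly $\eps^{-1}T_B\Theta\sI_jy$.

Let $\sO_j$ be $\eps T_B$, viewed as a map into the $B$-registers, followed by the rest of the route. Then $M_j$ changes by exactly $\sO_j\Theta\sI_j$. This identity holds for all data near the base family. For the base family, the computation in (a) shows that $\sI_j$ and $\sO_j$ are within $O(\sqrt\eps)$ of the projection and the inclusion.

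Now fix $\eps$ small. Properties (a)--(c) have been reduced to finitely many strict inequalities on compact sets. They therefore hold on a neighborhood $\cW$ of the base family.
\end{proof}

\section{Creating stable cycles}\label{sec:create}

\subsection{Preliminaries}

In this section, $o(1)$ denotes a quantity bounded by a function of $\delta$ that tends to $0$ as $\delta\to0$ and depends only on the model. We take $\delta$ small enough for finitely many such bounds, and fix a $C^\infty$ family in $\cW$.

Let $\Alg$ be $C^{r+1}(\II)$ with the norm
\[
\|\varphi\|=\sup_a\Big(\|\jet_a\varphi\|+\vartheta\sum_{|\alpha|=r+1}\frac{|\partial^\alpha\varphi(a)|}{\alpha!}\Big).
\]
For $0<\vartheta\le1$ this is a commutative Banach algebra, and $\jet_a:\Alg\to\JJ$ has norm at most $1$. We choose $\vartheta$, depending on the family, so small that the bounds in (a) and (c) of Proposition~\ref{prop:real} hold in $\Alg$.

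The matrix $M_0^0$ is diagonal, with entries $1,L,0,\dots,0$. Let $\Pi^0_i$ be its three spectral projections. Let $\Pi_i$ be the Riesz projections of $M_0$ over $\Alg$, defined by small circles around $1$, $L$ and $0$. The matrix $\sum_i\Pi_i\Pi_i^0$ equals the identity up to $o(1)$ and intertwines $\Pi_i^0$ with $\Pi_i$. After this change of coordinates,
\[
M_0=\operatorname{diag}(\rho_0,\rho_1,\hat M),\qquad \rho_0=1+o(1),\quad \rho_1=L+o(1),\quad \hat M=o(1),
\]
and all the $M_j$, $\sO_j$, $\sI_j$ remain within $o(1)$ of their model values. We use the new coordinates until the end of this section. In them, $D_j$ contains the open cone
\[
D_j'=\{h>0,\ |u-c_jh|<\Delta h/6,\ |z|<2Rh,\ |g|<h/2\}.
\]
We write $h^*,u^*,z^*,g^*$ for the coordinate covectors and $\mathbf e_u,\mathbf e_z$ for basis vectors. We fix a color and omit it from the symbols $\inn$ and $\out$.

\subsection{Approximate tangencies}

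A projective line is described by $\xi=(p,s,\gamma)$, where $p$ is its \emph{position}, $s$ is its \emph{slope} and $\gamma$ is a $(d-4)\times2$ matrix. It is spanned by the columns of
\[
U(\xi)=\begin{pmatrix}1&0\\0&1\\p&s\\ \multicolumn{2}{c}{\gamma}\end{pmatrix}.
\]
The unstable line of $M_0$ is $\xi=0$.

For a steering symbol $j$ and $\|\xi\|\le R$, let $E_j(\xi)$ be the top $2\times2$ block of $M_jU(\xi)$. It is invertible, and
\begin{equation}\label{eq:E}
E_j(\xi)^{-1}=\begin{pmatrix}1&0\\c_j&1/L\end{pmatrix}+o(1).
\end{equation}
Define $\Phi_j$ by $M_jU(\xi)=U(\Phi_j(\xi))E_j(\xi)$. Direct computation with the model maps gives
\begin{equation}\label{eq:Phi}
\Phi_j(\xi)=\big(\beta_j(p+c_js-q_j),\ (\beta_j/L)s+q_j',\ 0\big)+\varrho_j(\xi).
\end{equation}

For $\|\theta\|\le R$, let $\Theta_\inn(\theta)=2\theta\,\mathbf e_z\otimes h^*$. Define $\Phi_\inn(\theta)$ and $E_\inn(\theta)$ in the same way from $(M_\inn+\sO_\inn\Theta_\inn(\theta)\sI_\inn)U(0)$. Then \eqref{eq:E} holds for $E_\inn$, and
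\[
\Phi_\inn(\theta)=(2\theta,0,0)+\varrho_\inn(\theta).
\]
Finally, the image of a line under $M_\out$ lies in the stable hyperplane exactly when the row
\[
\psi(\xi):=u^*M_\out U(\xi)=(p,s)+\varrho_\out(\xi)
\]
vanishes.

On the ball of radius $R$, every remainder $\varrho$ has supremum norm and Lipschitz constant $o(1)$. All these maps are given by rational expressions. They make sense, with the same bounds, over $\Alg$ and over $\JJ$, and they commute with $\jet_a$.

\begin{lemma}\label{lem:bvp}
For every word $j_1\dots j_n$ of steering symbols, there is a unique sequence $(\theta,\xi_0,\dots,\xi_n)$ over $\Alg$, with all entries of norm at most $R$, such that
\[
\xi_0=\Phi_\inn(\theta),\qquad \xi_i=\Phi_{j_i}(\xi_{i-1})\quad(1\le i\le n),
\]
and the first entry of $\psi(\xi_n)$ is zero. The same holds over $\JJ$ for the jets at any point $a$, and that solution is the jet of the solution over $\Alg$.
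\end{lemma}

\begin{proof}
We solve for positions backward and for the other variables forward. Superscripts denote components, and $j=j_i$. The conditions say that the sequence is a fixed point of the map $\mathcal T$ given by
\begin{align*}
\theta&\leftarrow\tfrac12\big(p_0-\varrho^p_\inn(\theta)\big),&
(s_0,\gamma_0)&\leftarrow\big(\varrho^s_\inn(\theta),\varrho^\gamma_\inn(\theta)\big),\\
p_{i-1}&\leftarrow\beta_j^{-1}\big(p_i-\varrho^p_j(\xi_{i-1})\big)-c_js_{i-1}+q_j,&
s_i&\leftarrow(\beta_j/L)s_{i-1}+q_j'+\varrho^s_j(\xi_{i-1}),\\
p_n&\leftarrow-\varrho^p_\out(\xi_n),&
\gamma_i&\leftarrow\varrho^\gamma_j(\xi_{i-1}).
\end{align*}
We have $\beta_j^{-1}\le\frac23$, $\beta_j/L\le\frac23$, $c_j\le\frac1{12}$ and $\|q_j\|,\|q'_j\|\le R/4-1$. So $\mathcal T$ preserves the ball of radius $R$ and has Lipschitz constant at most $\frac34+o(1)\le\frac45$, whatever the word. The last statement follows from uniqueness.
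\end{proof}

The solution is bounded in $\Alg$ for every word. The next lemma shows that a suitable word makes both the required perturbation and the remaining error nearly flat at a given parameter.

\begin{lemma}\label{lem:steer}
For every $a\in\II$ and $\eta>0$ there is a word whose solution satisfies $\|\jet_a\theta\|\le\eta$ and $\|\jet_a\psi(\xi_n)\|\le\eta$.
\end{lemma}

\begin{proof}
We work over $\JJ$ and omit $\jet_a$. The word has length $n=2l$.

\emph{First half.} Start from $\xi^+_0=\Phi_\inn(0)=o(1)$. If $\|\xi^+_{i-1}\|\le1$, use \eqref{eq:net} to choose $q$ within $\frac12$ of its position, and set $j_i=\pos(q)$. By \eqref{eq:Phi}, the position of $\xi_i^+=\Phi_{j_i}(\xi^+_{i-1})$ has norm at most $\frac32(\frac12+\frac1{12})+o(1)<1$. Its other entries are also smaller than $1$. This defines $j_1,\dots,j_l$.

\emph{Second half.} We pull the stable hyperplane backward. Consider covectors
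\[
\varphi=z^*-\bar ph^*-\bar su^*-\bar\nu\cdot g^*
\]
with \emph{data} $(\bar p,\bar s,\bar\nu)$. The covector $u^*M_\out$ is an invertible multiple of such a covector $\varphi_n$, with data $o(1)$.

Suppose $\varphi_i$ has data of norm at most $1$. Choose $q$ with $\|\bar s-q\|\le\frac12$, and set $j=j_i=\slo(q)$. Then $\varphi_iM_j$ is an invertible multiple of a covector $\varphi_{i-1}$ with data
\[
\Big(\beta_j^{-1}\bar p-\tfrac32c_j(\bar s-q),\ \tfrac32(\bar s-q),\ 0\Big)+o(1).
\]
These again have norm at most $1$. This defines $j_n,\dots,j_{l+1}$ and $\varphi_n,\dots,\varphi_l$.

The equation $\varphi U(\xi)=0$ reads $(p,s)=(\bar p,\bar s)+\bar\nu\gamma$. Let $\xi^-_l$ be the line with $\gamma=0$ annihilated by $\varphi_l$, and put $\xi_i^-=\Phi_{j_i}(\xi^-_{i-1})$ for $l<i\le n$. By induction, $\varphi_iU(\xi_i^-)=0$ and the $\gamma$-part of $\xi^-_i$ is $o(1)$, so $\|\xi_i^-\|\le2$. In particular, $\psi(\xi_n^-)=0$.

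\emph{Gluing.} The sequence
\[
\hat\xi=(0,\xi_0^+,\dots,\xi_l^+,\xi^-_{l+1},\dots,\xi^-_n)
\]
is left unchanged by $\mathcal T$ except at the indices $l$ and $l+1$. Each component of $\mathcal T$ involves only neighboring indices. So $\mathcal T^{l-1}\hat\xi$ still has first entry $0$ and last entry $\xi_n^-$. It is within $2R(4/5)^{l-1}$ of the fixed point, and the lemma follows by taking $l$ large.
\end{proof}

\subsection{From a tangency to a sink}

Fix a word and its solution over $\Alg$. Let
\[
W=M_{j_n}\cdots M_{j_1}\big(M_\inn+\sO_\inn\Theta_\inn(\theta)\sI_\inn\big).
\]

\begin{lemma}\label{lem:sink}
There are $3\times3$ matrices $\Theta^m_\out$ over $\Alg$, converging as $m\to\infty$ to a matrix $\Theta_\out$, with the following properties.
\begin{enumerate}[\rm(a)]
\item We have $\|\Theta_\out\|\le C_1$ and $\|\jet_a\Theta_\out\|\le C_1\|\jet_a\psi(\xi_n)\|$ for all $a$. The constant $C_1$ depends only on the model.
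\item Put $T_m=(M_\out+\sO_\out\Theta^m_\out\sI_\out)W$. For all large $m$ and all $a\in\II$, the matrix $M_0^mT_m$ has a simple positive eigenvalue that strictly dominates the others in modulus. It has an eigenvector whose orbit under the successive factors visits
\[
D'_\inn,\ D'_{j_1},\dots,D'_{j_n},\ D'_\out,\text{ and then }D'_0\ (m\text{ times}).
\]
\end{enumerate}
Here $M_0^m$ denotes the $m$-th power of $M_0$, for $m\ge1$.
\end{lemma}

\begin{proof}
We first find a point of the unstable line with the right itinerary. Put $u_n=c_\out$. Define $u_{i-1}$ by requiring $(1,u_{i-1})^{\mathsf T}$ to be proportional to $E_{j_i}(\xi_{i-1})^{-1}(1,u_i)^{\mathsf T}$. Define $\bar u$ from $u_0$ in the same way, using $E_\inn(\theta)$. By \eqref{eq:E} and induction, all these elements have norm less than $1$, and
\[
\|u_{i-1}-c_{j_i}\|,\ \|\bar u-c_\inn\|\le1/L+o(1)<\Delta/6.
\]
Let $\bar y=(1,\bar u,0,0)\in D'_\inn$. Its successive images under the factors of $W$ are positive multiples of the vectors $U(\xi_i)(1,u_i)^{\mathsf T}$. Since $\|\xi_i\|\le R$ and $\gamma_i=o(1)$, they lie in $D'_{j_1},\dots,D'_{j_n},D'_\out$.

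Next, let $\varphi_m=u^*-\bar u(\rho_0/\rho_1)^mh^*$, and let $\sI'$ consist of the first two rows of $\sI_\out$. Define the row
\[
\omega_m=-(\varphi_m\sO_\out\mathbf e_u)^{-1}\,\varphi_mM_\out U(\xi_n)\,\big(\sI'U(\xi_n)\big)^{-1},
\]
and set $\Theta_\out^m=\mathbf e_u\otimes(\omega_m,0)$. Both inverted factors equal the identity up to $o(1)$. Since $\varphi_m\to u^*$ in $\Alg$, part (a) follows.

By construction, $\varphi_m(M_\out+\sO_\out\Theta^m_\out\sI_\out)U(\xi_n)=0$. So $\varphi_mT_m$ vanishes on the plane $\Sigma=\{z=0,\ g=0\}$. For $y\in\Sigma$, the $(h,u)$ part of $M_0^mT_my$ is therefore $\rho_0^m\,h(T_my)\,(1,\bar u)$.

Now evaluate at $a\in\II$. The matrices $T_m$ converge to a matrix $T_\infty$. In blocks corresponding to $(h,u)$ and $(z,g)$,
\[
\rho_0^{-m}M_0^mT_m=\begin{pmatrix}\bar y\otimes h^*T_m|_\Sigma&O\big((\rho_1/\rho_0)^m\big)\\[3pt]
O\big((4L)^{-m}\big)&O\big((4L)^{-m}\big)\end{pmatrix},
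\]
because $\hat M/\rho_0$ has operator norm at most $1/(4L)$. Conjugate by $\operatorname{diag}(1,1,(2L)^{-m},\dots,(2L)^{-m})$. This multiplies the upper right block by $(2L)^{-m}$ and the lower left block by $(2L)^m$. Since $\rho_1/\rho_0<2L$, the result converges, uniformly in $a$, to a matrix of rank one with eigenvector $\bar y$ and eigenvalue $h(T_\infty\bar y)$.

This eigenvalue is positive, since each factor multiplies $h$ by $1+o(1)$ along the orbit of $\bar y$. So for large $m$ there is a simple dominant positive eigenvalue. Its eigenvector $y_m$ tends to $\bar y$, both before and after undoing the conjugation. The orbit of $y_m$ therefore visits $D'_\inn,\dots,D'_\out$ as required.

It remains to consider the vectors $M_0^iT_my_m$ for $0\le i<m$, with $M_0$ applied $i$ times. By the eigenvector equation, their ratio $u/h$ equals $(\rho_0/\rho_1)^{m-i}u(y_m)/h(y_m)$. This is at most $1/L+o(1)<\Delta/6$ in modulus. The ratio $|(z,g)|/h$ is $o(1)$ at $i=0$, because the model map $\out$ has $z'=0$ and $g'=0$, and $\sO_\out\mathbf e_u=\mathbf e_u+o(1)$. It only decreases afterwards. So these vectors lie in $D_0'$.
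\end{proof}

\section{Completing the proofs of Theorems~\ref{thm:main} and~\ref{thm:family}}

Let $\cV$ be the set of the vertices $v^{\inn(\kappa)}$, over all colors $\kappa$. For $N\ge1$, let $\mathcal O_N\subset\DD$ be the set of eigenvalue data that admit a stable cycle $\cC$ with
\begin{equation}\label{eq:depth}
0<\min\{\nu(\cV):\nu\in\Gamma(\cC)\}<1/N.
\end{equation}
A stable cycle persists under small changes of the data, and its polygon varies continuously. So $\mathcal O_N$ is open. By Theorem~\ref{thm:cycle}, every diffusion with data in $\bigcap_N\mathcal O_N$ has infinitely many statistical attractors.

\begin{proposition}\label{prop:dense}
For each $N$, the families with values in $\mathcal O_N$ form an open and dense subset of $\cW$.
\end{proposition}

\begin{proof}
Openness follows from the compactness of $\II$. For density, it suffices to approximate a $C^\infty$ family in $\cW$, to which Section~\ref{sec:create} applies.

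\emph{The perturbation.} Divide $\II$ into closed cubes $\sQ$ of small side $\eta$, colored by the parities of their coordinates in the grid. Choose smooth cutoffs $\chi_\sQ$ equal to $1$ on $\sQ$, supported within $\eta/3$ of $\sQ$, with $|\partial^\alpha\chi_\sQ|\le C\eta^{-|\alpha|}$ for $|\alpha|\le r$. Cutoffs of the same color have disjoint supports. When $k=0$ there is one cube, $\chi_\sQ=1$, and $\eta$ is just a small number.

For each cube, apply Lemma~\ref{lem:steer} at its center, with its color and with tolerance $\eta^{r+1}$. Then apply Lemma~\ref{lem:sink} with a large $m$. We obtain matrices $\Theta^\sQ_\inn$ and $\Theta^\sQ_\out$. Their norms in $\Alg$ are at most $C$, and their jets at the center have norm at most $C\eta^{r+1}$, where $C$ does not depend on $\eta$ or on the word. By Taylor's formula, on the support of $\chi_\sQ$,
\[
|\partial^\alpha\Theta^\sQ_\inn|+|\partial^\alpha\Theta^\sQ_\out|\le C\vartheta^{-1}\eta^{r+1-|\alpha|},\qquad|\alpha|\le r.
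\]

For each color $\kappa$, use Proposition~\ref{prop:real}(c) to perturb route $\inn(\kappa)$ by $\sum_\sQ\chi_\sQ\Theta^\sQ_\inn$ and route $\out(\kappa)$ by $\sum_\sQ\chi_\sQ\Theta^\sQ_\out$. Both sums run over the cubes of color $\kappa$. By the Leibniz rule, the perturbation of the family is $O(\eta)$ in $C^r$. In particular, the new family belongs to $\cW$ when $\eta$ is small.

\emph{The stable cycle.} Let $a$ lie in a cube $\sQ$ of color $\kappa$. Consider the concatenation $\cC$ of the routes
\[
\inn(\kappa),\ j_1,\dots,j_n,\ \out(\kappa),\ \underbrace{0,\dots,0}_{m},
\]
where $j_1\dots j_n$ is the word chosen for $\sQ$. It uses no route of another color. So its return map at $a$ is a positive multiple of the matrix in Lemma~\ref{lem:sink}(b).

The orbit of the dominant eigenvector lies in the appropriate cones $D_j$. Each of its points is a positive multiple of the image of the preceding one, cyclically. By Proposition~\ref{prop:real}(b), all these points lie in $H^+$, and hence the eigenvector follows $\cC$.

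On $D_j$ we have $h(M_jy)\ge h(y)/2$, so each route multiplies $h$ by at least $\eps^{-2}/2\ge2$. The dominant eigenvalue therefore exceeds $1$, and $\cC$ is a stable cycle.

\emph{The bound \eqref{eq:depth}.} The minimum is positive because $\cC$ passes through $\cV$. Let $h_0$ be the value of $h$ at the beginning of a block of $m$ routes $0$, in the self-similar orbit that defines $\nu_t$. By Proposition~\ref{prop:real}(b) and the doubling of $h$, the total time elapsed before the block is at most $Ch_0$. The block itself lasts at least $2^{m-1}h_0/C$, and it does not visit $\cV$. At its end, $\nu_t(\cV)\le C^22^{1-m}$. This is less than $1/N$ once $m$ is large.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:family}]
By Proposition~\ref{prop:dense} and Baire's theorem, the families with values in $\bigcap_N\mathcal O_N$ form a dense $G_\delta$ subset of $\cW$. This proves Theorem~\ref{thm:family}, with $d_0=4K+3$. For $k=0$ we have $4K+3=31$, and Theorem~\ref{thm:main} follows with $\mathcal U=\cW$ and $\mathcal R=\mathcal U\cap\bigcap_N\mathcal O_N$.
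\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:repl}]
The frequencies in \eqref{eq:repl} solve \eqref{eq:sde} on the simplex of dimension $n-1$, with
\[
b_i(x)=x_i\big((\mathsf Ax)_i-x\cdot\mathsf Ax\big),\qquad \sigma_i(x)=\varsigma_ix_i(\vx i-x).
\]
All three assumptions hold. The eigenvalue at $\vx j$ for the facet $\{x_i=0\}$ is $\mathsf A_{ij}-\mathsf A_{jj}$. The map $\mathsf A\mapsto\lambda(b)$ is linear and onto, hence open, which gives the first claim.

Adding a constant to a column of $\mathsf A$ does not change $b$. So we may arrange that $\mathsf A_{jj}=1$ for $\vx j\in\cV$ and $\mathsf A_{jj}=0$ otherwise. The It\^o drift of $\ln\sum_iN_i$ is a continuous function of $X$, equal to $\mathsf A_{jj}$ at $\vx j$, and its martingale part is $o(t)$. On the event $\Gamma^x=\Gamma(\cC)$, the lower growth rate is thus $\min\{\nu(\cV):\nu\in\Gamma(\cC)\}$. By Theorem~\ref{thm:main}, this takes infinitely many values.
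\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Scope of the results}

There are only finitely many sets of vertices. So infinitely many of the attractors in Theorem~\ref{thm:main} are mixtures of exactly the same ergodic measures. They differ in the order and the relative lengths of the epochs during which these measures are sampled. Knowing which ergodic measures a trajectory observes, in the sense of \cite{BRY}, therefore leaves infinitely many possibilities for its statistics.

We have not tried to minimize the dimension $31$, and the dimension in Theorem~\ref{thm:family} depends on $k$ and $r$. We do not claim that the attractors we construct carry total probability one. Our results are in the sense of Baire category, for single systems and for families. They do not decide whether the eigenvalue data with infinitely many attractors have positive Lebesgue measure. The systems of \cite{HNS} live on an orthant, and our theorems concern the compact analogue of that setting.

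\subsection{Connections with the existing work}

Theorem~\ref{thm:cycle} extends the description of stable stochastic cycles in \cite{BRY} to arbitrary closed edge paths in any dimension. The piecewise linear flow behind it is classical. It appears in the transition matrices of heteroclinic cycles \cite{KM}, in the link between replicator dynamics and fictitious play \cite{GH,BP}, and for general polytopes in \cite{ADP}. The same kind of flow governs random walks in orthants \cite{Mal}, where Gamarnik \cite{Gam} used it to simulate counter machines. The idea of programming the flow by assigning velocities to faces, as in Proposition~\ref{prop:real}, is in that spirit.

The creation of sinks from a persistent homoclinic tangency is due to Newhouse \cite{New}. The covering property \eqref{eq:net} is the mechanism of the blenders of Bonatti and D\'{\i}az \cite{BD}. Its use on spaces of jets, and the use of $2^k$ copies of the construction to cover all parameters, are due to Berger \cite{Ber}, whose theorem on generic families of smooth maps is the model for Theorem~\ref{thm:family}. Those results do not apply here, since our return maps are piecewise projective and depend on finitely many numbers. A tangency must hold along an entire line, so the position and the slope have to be steered separately.

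Infinitely many coexisting sinks have been found at special parameters of piecewise linear maps \cite{Sim}. Chawanya \cite{Cha} reported infinitely many attractors accumulating on a heteroclinic network of a deterministic replicator equation. Attractors inside the simplex cannot coexist under elliptic noise. Ours survive because they lie on the boundary, where the finiteness theorem of \cite{Ara} does not apply.

Attraction to a face is proved for Kolmogorov systems in \cite{HN}, under the additional assumption that the boundary of the face repels within the face. General criteria for persistence and extinction are developed in \cite{Ben,FS,BHT}. The proof of Theorem~\ref{thm:face} uses a generalized coupling in the manner of \cite{HMS}. It needs only the ergodic theorem on the face, and no bound on return times beyond what that theorem provides.

\begin{thebibliography}{99}
\small

\bibitem{ADP} H.~N. Alishah, P.~Duarte and T.~Peixe, Asymptotic Poincar\'e maps along the edges of polytopes, \emph{Nonlinearity} 33 (2020).

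\bibitem{Ara} V.~Ara\'ujo, Attractors and time averages for random maps, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000).

\bibitem{BRY} Y.~Bakhtin, R.~Raqu\'epas and L.-S. Young, Random attractors and nonergodic attractors for diffusions with degeneracies, arXiv:2508.20968.

\bibitem{Ben} M.~Bena\"im, Stochastic persistence, arXiv:1806.08450.

\bibitem{BHT} M.~Bena\"im, L.~Hahn and O.~Tough, Stochastic extinction: convergence in distribution, arXiv:2611.34034.

\bibitem{Ber} P.~Berger, Generic family with robustly infinitely many sinks, \emph{Invent. Math.} 205 (2016).

\bibitem{BP} O.~Biggar and C.~Papadimitriou, Computing stable limit cycles of learning in games, arXiv:2602.11315.

\bibitem{BD} C.~Bonatti and L.~J. D\'{\i}az, Persistent nonhyperbolic transitive diffeomorphisms, \emph{Ann. of Math.} 143 (1996).

\bibitem{Cha} T.~Chawanya, Infinitely many attractors in game dynamics system, \emph{Progr. Theoret. Phys.} 95 (1996).

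\bibitem{FS} J.~F\"oldes and D.~Stacy, Stochastic extinction, an average Lyapunov function approach, arXiv:2407.19606.

\bibitem{FH} D.~Fudenberg and C.~Harris, Evolutionary dynamics with aggregate shocks, \emph{J. Econom. Theory} 57 (1992).

\bibitem{Gam} D.~Gamarnik, On deciding stability of constrained homogeneous random walks and queueing systems, \emph{Math. Oper. Res.} 27 (2002).

\bibitem{GH} A.~Gaunersdorfer and J.~Hofbauer, Fictitious play, Shapley polygons, and the replicator equation, \emph{Games Econom. Behav.} 11 (1995).

\bibitem{HMS} M.~Hairer, J.~C. Mattingly and M.~Scheutzow, Asymptotic coupling and a general form of Harris' theorem with applications to stochastic delay equations, \emph{Probab. Theory Related Fields} 149 (2011).

\bibitem{HN} A.~Hening and D.~H. Nguyen, Coexistence and extinction for stochastic Kolmogorov systems, \emph{Ann. Appl. Probab.} 28 (2018).

\bibitem{HNS} A.~Hening, D.~H. Nguyen and S.~J. Schreiber, A classification of the dynamics of three-dimensional stochastic ecological systems, \emph{Ann. Appl. Probab.} 32 (2022).

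\bibitem{KM} M.~Krupa and I.~Melbourne, Asymptotic stability of heteroclinic cycles in systems with symmetry, \emph{Ergodic Theory Dynam. Systems} 15 (1995).

\bibitem{LKYJ} W.-H. Lin, E.~Kussell, L.-S. Young and C.~Jacobs-Wagner, Origin of exponential growth in nonlinear reaction networks, \emph{Proc. Natl. Acad. Sci. USA} 117 (2020).

\bibitem{Mal} V.~A. Malyshev, Networks and dynamical systems, \emph{Adv. in Appl. Probab.} 25 (1993).

\bibitem{New} S.~E. Newhouse, Diffeomorphisms with infinitely many sinks, \emph{Topology} 13 (1974).

\bibitem{Pal} J.~Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000).

\bibitem{Sim} D.~J.~W. Simpson, Sequences of periodic solutions and infinitely many coexisting attractors in the border-collision normal form, \emph{Internat. J. Bifur. Chaos} 24 (2014).

\end{thebibliography}

\end{document}
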